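\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
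\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Pf}{Pf}

\title{Almost special Cremona transformations whose base locus\\
is subcanonical or of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Cremona transformation is special if its base locus is smooth and irreducible.
We study a larger class, in which the base locus may be singular provided that its
singular points have preimage of codimension at least three in the graph. With no
restriction on degree or dimension, we prove the following. If the base locus has
codimension two, the transformation is determinantal or its inverse is Pfaffian.
If the base locus is subcanonical, the transformation is Pfaffian or quadro-quadric.
If the hyperplane class generates the divisor class group of the base locus, then
besides the Pfaffian transformations there are exactly five, acting on
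$\PP^{14}$, $\PP^{20}$, $\PP^{26}$, $\PP^{26}$ and $\PP^{32}$.
\end{abstract}

\section{Introduction}
Let $\varphi:\PP^n\dashrightarrow\PP^n$ be a complex Cremona transformation of
\emph{type} $(d_1,d_2)$, that is, $\varphi$ and $\varphi^{-1}$ are given by coprime
forms of degrees $d_1\geq2$ and $d_2\geq2$. Let $\B$ be its base scheme,
$\B^\circ$ the open set where this scheme is smooth, and
$\Sing\B=\B\setminus\B^\circ$. The graph $\Gamma$ of $\varphi$ is the blow-up of
$\PP^n$ along $\B$. One calls $\varphi$ \emph{special} if $\B$ is smooth and
irreducible. We call it \emph{almost special} if
\begin{quote}
$\B$ is irreducible and the preimage of $\Sing\B$ has codimension at least $3$ in $\Gamma$.
\end{quote}
This holds, for instance, when $\B$ is a normal local complete intersection variety.
We borrow the name from \citet{sta-examples}, where it is used informally.
We say that $\B$ is \emph{subcanonical} if $\omega_{\B^\circ}^{\otimes2}$ is a power of
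$\O_{\B^\circ}(1)$; the square is there to include the Veronese surface.
Transformations are always considered up to projectivities of source and target.

Two infinite series are classical. A transformation is \emph{determinantal} if its
defining forms are the maximal minors of an $n\times(n+1)$ matrix of linear forms.
It is \emph{Pfaffian} if $n$ is even and they are the principal Pfaffians of order $n$
of a skew-symmetric matrix of linear forms of size $n+1$. The general members of both
series are almost special, but they are special only for $n\leq5$ and $n\leq8$,
respectively.

The published classifications of special transformations fix a small invariant.
\citet{CK89} treated $\dim\B\leq2$, and \citet{sta-cubic} completed the cases
$\dim\B=3$ and $n\leq7$. \citet{ESB} treated $\codim\B=2$, and showed that type $(2,2)$
gives the four Severi varieties. \citet{russo} dealt with further quadratic types.
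For arbitrary degree and large $n$, \citet{CK91} obtained restrictions by assuming
Hartshorne's conjecture on complete intersections. Among transformations with singular
base locus, those of type $(2,2)$ correspond to Jordan algebras of rank three
\citep{PR}. A notable one acts on $\PP^{20}$ and comes from the sextonions \citep{LM}.
\citet{sta-examples} found by computer an explicit transformation of $\PP^{20}$ with
the same numerical features, and observed that it seems to sit beside the Severi examples.

The main results of this paper, Theorems \ref{thm:main} and \ref{thm:five}, fix neither
the degree nor the dimension, and do not require smoothness. For an almost special
$\varphi$ they say:
\begin{enumerate}[(I)]
\item if $\codim\B=2$, then $\varphi$ is determinantal or $\varphi^{-1}$ is Pfaffian;
\item if $\B$ is subcanonical, then $\varphi$ is Pfaffian or of type $(2,2)$;
\item if $\Pic\B^\circ$ is generated by $\O(1)$, then $\varphi$ is Pfaffian or one of five
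explicit transformations, one of which is the sextonionic one.
\end{enumerate}
Statement (I) extends the codimension two theorem of Ein and Shepherd-Barron to a class
with members in every dimension. For special transformations, the hypothesis of (III) is
automatic as soon as $2\dim\B\geq n+2$. We do not classify the transformations whose base
locus has codimension at least three and is not subcanonical; see
Subsection \ref{sub:open}.

The proof compares the second Chern character of the graph as seen from its two
projections. If the base locus of $\varphi^{-1}$ has codimension at least three, this gives
two equations that determine the type. If it has codimension two, the two computations
differ by a cycle lying over the points where the syzygies of $\varphi^{-1}$ are not
locally free. We have no control on the fibres over these points, and this is the main
difficulty. We show that the cycle satisfies a positivity property which forces it to
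vanish. The syzygy sheaf is then known along one plane, and this suffices to recover a matrix.

Section \ref{sec:tools} contains the tools, Section \ref{sec:main} proves (I) and (II), and
Section \ref{sec:quadro} proves (III) and gives applications.

\section{Some methods for the syzygies of a Cremona transformation}\label{sec:tools}
In this section $\varphi=[f_0,\dots,f_n]$ is any Cremona transformation of type $(d_1,d_2)$.
Its inverse is $[g_0,\dots,g_n]$, with base scheme $\B'$. We use coordinates $x$ on the
source and $y$ on the target. Let $\sigma,\tau:\Gamma\to\PP^n$ be the two projections, $H,H'$
the pull-backs of the hyperplane classes, and $\N$ the normal bundle of the smooth part of
$\Gamma$ in $\PP^n\times\PP^n$. Put
\[
\Sy=\ker\bigl(\O^{n+1}\xrightarrow{f}\O(d_1)\bigr),\qquad
\Sy'=\ker\bigl(\O^{n+1}\xrightarrow{g}\O(d_2)\bigr).
\]
These sheaves are reflexive of rank $n$. They are locally free outside minimal closed sets
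$D$ and $D'$ of codimension at least $3$.

\subsection{Comparing syzygies with the normal bundle of the graph}
\begin{lem}\label{lem:conormal}
\begin{enumerate}[(a)]
\item Suppose that $\B'$ is irreducible, generically smooth, of codimension $2$ and degree $\mu$.
Then $c_2(\Sy')=d_2^2-\mu=H^2H'^{\,n-2}$ and $D'\subset\Sing\B'$. The natural map
$\tau^*\Sy'\to\N^\vee(H)$ is an isomorphism over the complement of $\Sing\B'$.
\item Let $\Lambda\simeq\PP^p$ be the fibre of $\sigma$ over a point of $\B^\circ$. Then
$\tau$ embeds $\Lambda$ linearly, and
$\N^\vee|_\Lambda\simeq\Omega_\Lambda(1)\oplus\O_\Lambda(-1)^{n-p}$.
\end{enumerate}
The same holds with source and target exchanged.
\end{lem}
\begin{proof}
(a) The numbers are computed on a general plane, which meets $\B'$ in $\mu$ reduced points.
A local section of $\Sy'$ is an equation of $\Gamma$ which is linear in $x$; this defines the map.
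Outside $\Sing\B'$ the sheaf $\Sy'$ is locally free and $\Gamma=\PP(\I_{\B'})$. So there
$\Gamma$ is the zero scheme of a regular section of $\O(1)\boxtimes\Sy'^\vee$.

(b) The class $H'$ restricts to $\O_\Lambda(1)$. The bundle $\N|_\Lambda$ is the cokernel of
the map of normal bundles of $\Lambda$ in $\Gamma$ and in $\PP^n\times\PP^n$,
\[
\O^{n-p-1}\oplus\O(-1)\longrightarrow\O^n\oplus\O(1)^{n-p}.
\]
The component towards $\O^n$ is injective with cokernel $T_\Lambda(-1)$. Hence
$\N|_\Lambda$ is an extension of $T_\Lambda(-1)$ by $\O(1)^{n-p}$. It splits because
$H^1(\Omega_\Lambda(2))=0$.
\end{proof}

\subsection{Checking local freeness along a surface}
The equality case of the next lemma is a local Lefschetz argument in the manner of
\citet{SGA2}.

\begin{lem}\label{lem:c2}
Let $\F$ be a reflexive sheaf on $\PP^n$, with non-free locus $\Delta$. Let $u:T\to\PP^n$ be a
morphism from a smooth irreducible projective surface, with $u^{-1}(\Delta)$ finite. Then
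\[
c_2\bigl((u^*\F)^{\vee\vee}\bigr)\leq c_2(\F)\cdot\bigl(u^*\O(1)\bigr)^2,
\]
and equality implies $u^{-1}(\Delta)=\emptyset$.
\end{lem}
\begin{proof}
The map $T\times\mathrm{PGL}_{n+1}\to\PP^n$, $(t,\gamma)\mapsto\gamma u(t)$, is smooth. So the
pull-back $\widetilde\F$ of $\F$ is reflexive, and its non-free locus is the preimage $\Sigma$ of
$\Delta$, of codimension at least $3$. Near the identity, $\Sigma$ is finite over a proper closed
subset of the group. Choose a complete flag $C_1\subset C_2\subset\cdots$ of smooth germs at the
identity, with $\dim C_i=i$ and $C_1$ not contained in that subset. Then
$\Sigma\cap(T\times C_i)$ has codimension at least $3$ in $T\times C_i$. Let $\F_i$ be the
reflexive hull of $\widetilde\F|_{T\times C_i}$.

The sheaf $\F_1$ is flat over $C_1$. Its general fibre has second Chern number
$c_2(\F)(u^*\O(1))^2$. Its fibre at the identity is torsion-free, of some finite colength $\ell$ in
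$(u^*\F)^{\vee\vee}$. Hence the two sides of the inequality differ by $\ell\geq0$.

Suppose $\ell=0$, and let $t\in T$. Then $\F_1$ is free at $(t,1)$. We show that if $\F_i$ is free at
this point, so is $\F_{i+1}$; the last step gives $(t,1)\notin\Sigma$. Let $R$ be the local ring of
$T\times C_{i+1}$ at $(t,1)$ and $z\in R$ an equation of $T\times C_i$. Put
$U=\operatorname{Spec}R\setminus\Sigma$ and $U_0=U\cap\{z=0\}$. The restriction of $\F_{i+1}$ to
$U_0$ is trivial, and $H^1(U_0,\O)=0$ because we removed a set of codimension at least $3$.
So $z$ acts surjectively on $H^1(U,\F_{i+1})$. This module is finitely generated, since $\F_{i+1}$
is locally free on $U$ and $\Sigma$ has codimension at least $3$ \citep[VIII, 2.3]{SGA2}. Hence it
vanishes. A basis of $\F_{i+1}|_{U_0}$ therefore lifts to a map from a free $R$-module to
$\F_{i+1}$. The determinant of this map has no zero on $U_0$, so it is a unit. The map is thus an
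isomorphism on $U$, and by reflexivity everywhere.
\end{proof}

\subsection{Recovering a matrix from one plane}
Sections of $\Sy'(1)$ are the bilinear forms $b(x,y)$ vanishing on $\Gamma$. If some of them
generate $\Sy'(1)$ at a general point, they cut out $\Gamma$ at its general point. As $\sigma$ is
birational, the matrix $(\partial b_i/\partial y_j)$ of linear forms in $x$ then has rank $n$, and
its kernel is spanned by $(f_0,\dots,f_n)$. This is the principle behind the inversion method of
\citet{RS}. The next result produces such forms.

\begin{prop}\label{prop:plane}
Let $\Pi\not\subset\B'$ be a plane in the target, disjoint from $D'$.
\begin{enumerate}[(a)]
\item If $d_1=n$ and $\Sy'(1)|_\Pi$ is trivial, then $\varphi$ is determinantal.
\item Suppose that $2d_1=n$ and $\Sy'(1)|_\Pi\simeq\Omega_\Pi(2)\oplus\O^{n-2}$. Suppose also that
$\varphi$ contracts exactly one irreducible hypersurface, and that the closure of its image meets
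$\Pi$. Then $\varphi$ is Pfaffian.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\F=\Sy'(1)$. Let $w=(w_1,\dots,w_{n-2})$ be linear equations of $\Pi$, and $\Pi_M$ the scheme
defined by $(w)^M$. For $M>d_2+1$, every section of $\F|_{\Pi_M}$ extends to $\PP^n$. Indeed,
$\F|_{\Pi_M}$ injects into $\O_{\Pi_M}(1)^{n+1}$ because $\Pi\not\subset\B'$. So the section is a
vector of linear forms $l_j$ with $\sum l_jg_j\in(w)^M$, and this sum is zero for degree reasons.

(a) Since $H^1(\O_\Pi(j))=0$ for all $j$, a basis of $H^0(\F|_\Pi)$ lifts to every $\Pi_M$, hence to
$\PP^n$. We get an $n\times(n+1)$ linear matrix of rank $n$ annihilating $f$. Its signed maximal
minors have degree $n=d_1$, so they are a constant multiple of $f$.

(b) We first note:
\begin{itemize}
\item[$(*)$] if linear forms $\ell_i(y)$ have no common zero on $\Pi$, then the forms $\ell_i(f)$
have no common factor.
\end{itemize}
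Indeed, a common factor would define a hypersurface mapped into the linear space $\{\ell_i=0\}$,
which misses $\Pi$. This hypersurface would be contracted, against the hypothesis.

Take $M>d_2+3$ and $R=\CC[w]/(w)^M$. Consider the \v Cech complex of $\bigoplus_j\F(j)|_{\Pi_M}$ for
the three standard charts of $\Pi$. It consists of flat, hence free, graded $R$-modules. So it is
homotopy equivalent to a complex
\[
H^0_*(\F|_\Pi)\otimes R\xrightarrow{\ \partial^0\ }H^1_*(\F|_\Pi)\otimes R
\xrightarrow{\ \partial^1\ }H^2_*(\F|_\Pi)\otimes R
\]
whose differentials vanish modulo $(w)$. Here $H^0_*(\F|_\Pi)$ starts in degree $0$, where it has
dimension $n+1$, and $H^1_*(\F|_\Pi)=\CC\varepsilon$ lies in degree $-2$.

Suppose that $\partial^0s\neq0$ for some $s\in H^0(\F|_\Pi)$. Then $\partial^0s=\varepsilon Q$ for a
nonzero quadric $Q(w)$. From $Q\,\partial^1\varepsilon=0$ we get
$\partial^1\varepsilon\equiv0$ modulo $(w)^{M-2}$. So $\varepsilon$ lifts to an extension
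$0\to\F\to\E\to\O(2)\to0$ on $\Pi_{M-2}$. By the Euler sequence,
$\E|_\Pi\simeq\O(1)^3\oplus\O^{n-2}$, and this isomorphism lifts to $\Pi_{M-2}$. The map
$\O(1)^3\to\O(2)$ is given by linear forms $\ell_0,\ell_1,\ell_2$ that restrict to coordinates on
$\Pi$. Their Koszul relations give nonzero bilinear forms $b_0,b_1,b_2\in H^0(\F)$ with
$\sum\ell_i(y)b_i(x,y)=0$. Hence $b=L(x)\,\ell(y)$ for a nonzero skew $3\times3$ matrix $L$ of linear
forms. The vector $\ell(f)$ lies in the kernel of $L$, so it is proportional to a vector of linear
forms. Since $d_1\geq2$, this contradicts $(*)$.

Therefore all sections of $\F|_\Pi$ extend. They give a map $(b_0,\dots,b_n):\O^{n+1}\to\F$ that is
surjective along $\Pi$, hence outside a set of codimension at least $3$. As $c_1(\F)=1$, its kernel is
$\O(-1)$. After linear changes of the $b_i$ and of the $y_i$, the corresponding relation reads
$\sum_{i<\rho}y_ib_i=0$, where $y_0,\dots,y_{\rho-1}$ have no common zero on $\Pi$. Thus
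$b_i=\sum_{j<\rho}L_{ij}(x)y_j$ for $i<\rho$, with $L$ skew of size $\rho$. The full matrix
$(\partial b_i/\partial y_j)$ has rank $n$, so $L$ has rank $\rho-1$ and $\rho$ is odd. The kernel of
$L$ is spanned by its principal Pfaffians, of degree $(\rho-1)/2$, and also by
$(f_0,\dots,f_{\rho-1})$. By $(*)$, $(\rho-1)/2\geq d_1=n/2$. So $\rho=n+1$, and the Pfaffians are a
constant multiple of $f$.
\end{proof}

\section{Transformations whose base locus is subcanonical or of codimension two}\label{sec:main}
This section is devoted to the following result.

\begin{thm}\label{thm:main}
Let $\varphi$ be an almost special Cremona transformation of $\PP^n$.
\begin{enumerate}[(a)]
\item If $\codim\B=2$, then either $\varphi$ is determinantal, of type $(n,n)$, or $\varphi$ has type
$(n-1,n/2)$ and $\varphi^{-1}$ is Pfaffian.
\item If $\B$ is subcanonical, then either $\varphi$ is Pfaffian, of type $(n/2,n-1)$ and with
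$\codim\B=3$, or $\varphi$ has type $(2,2)$.
\end{enumerate}
\end{thm}

We have $n\geq3$, since a plane Cremona transformation cannot have one reduced point as its base
scheme. Let $W$ be the normalization of $\Gamma$; we keep the notation $\sigma,\tau,H,H'$ on $W$.
The open set $W^\circ=\sigma^{-1}(\PP^n\setminus\Sing\B)$ is a smooth blow-up, and its complement has
codimension at least $3$. Let $E\sim d_1H-H'$ be the exceptional divisor of $\sigma$, and put
$p=\codim\B-1$.

\subsection{The two contractions}
For special transformations the next lemma is due to \citet{ESB} and \citet{CK89}.

\begin{lem}\label{lem:ESB}
The morphism $\tau$ has exactly one exceptional prime divisor $E'$, and $E'\sim d_2H'-H$. The scheme
$\B'$ is irreducible and generically smooth. With $q=\codim\B'-1$, we have $-K_W\sim qH+pH'$ and
\begin{equation}\label{eq:numerics}
n+1=pd_1+q=qd_2+p .
\end{equation}
Moreover $g(f(x))=e(x)\,x$ for an irreducible form $e$.
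\end{lem}
\begin{proof}
We have $\Cl W=\Pic W^\circ=\ZZ H\oplus\ZZ H'$. On the other hand, $H'$ and the $\tau$-exceptional prime
divisors form a basis of $\Cl W$. So there is just one such divisor $E'$, and
$\I_{\B'}\O_W=\O(-kE')$ with $kE'\sim d_2H'-H$. Comparing the two bases gives $k=1$. The support of
$\B'$ is $Y=\tau(E')$, and the divisor of $e$ is $\sigma(E')$.

Let $q$ denote for the moment the discrepancy of $E'$. Comparing
$-(n+1)H+pE\sim-(n+1)H'+qE'$ gives the formula for $K_W$ and \eqref{eq:numerics}. Put $c'=\codim Y$.
As for any divisor over a smooth variety, $q\geq c'-1$, with equality only if $E'$ is the divisor
obtained by blowing up the generic point of $Y$.

Cut $W$ with $n-c'$ general members of $|H'|$ and $c'-2$ general members of $|H|$. We get a smooth
irreducible surface $T\subset W^\circ$ on which $H'$ is big. It contains a curve $C$ contracted by
$\tau$, since the fibres over $Y$ have dimension at least $c'-1$ and $H$ is ample on them. Then
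$C^2<0$ and $K_T\cdot C=-(q-c'+2)\,H\cdot C<0$. Hence $K_T\cdot C=-1$ and $q=c'-1$.

It follows that the integral closure of $\I_{\B'}$ is $\tau_*\O(-E')=\I_Y$. The maximal ideal of a
regular local ring has no proper reduction, so $\B'=Y$ at the generic point.
\end{proof}

We shall also use the following consequence of \eqref{eq:numerics}:
\begin{equation}\label{eq:numerics2}
(n+1)(d_2-1)=p(d_1d_2-1).
\end{equation}

\subsection{The second Chern character of the graph}
Let $j$ be the inclusion of $E\cap W^\circ$ in $W^\circ$, and $\nu$ the pull-back to $E\cap W^\circ$ of
the first Chern class of the normal bundle of $\B^\circ$. There is an exact sequence
$0\to T_{W^\circ}\to\sigma^*T_{\PP^n}\to j_*\mathcal Q\to0$, where $\mathcal Q$ has rank $p$ and
$c_1(\mathcal Q)=\nu-E$ \citep[Lemma 15.4]{fulton}. Riemann--Roch for $j$ gives
\[
2\ch_2(T_W)=(n+1)H^2+(p+2)E^2-2j_*\nu
\]
in $\CH^2(W^\circ)_\QQ$. This group equals $\CH_{n-2}(W)_\QQ$, so the identities below hold on the
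whole smooth locus of $W$.

If $\B$ is subcanonical, then $2\nu=tH$ for an integer $t$, and
\begin{equation}\label{eq:chsub}
2\ch_2(T_W)=(n+1)H^2+(p+2)E^2-tHE .
\end{equation}
If $\B$ has codimension $2$ and degree $\lambda$, the key formula \citep[Proposition 6.7]{fulton} gives
\begin{equation}\label{eq:key}
\lambda H^2=j_*\nu-E^2,
\end{equation}
and therefore
\begin{equation}\label{eq:chtwo}
2\ch_2(T_W)=(n+1-2\lambda)H^2+E^2 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main} when $q\geq2$}
We evaluate $2\ch_2(T_W)$ on two planes in the smooth locus of $W$.
\begin{itemize}
\item The first lies in a general fibre $\PP^q$ of $E'\to\B'$. The normal bundle of this fibre is the
sum of $\O(-1)$ and a trivial bundle. Here $H$ has degree $1$, $E$ has degree $d_1$, and the value
is $q+2$.
\item The second is a general plane of the target, which misses $\B'$. Here $H$ has degree $d_2$, $E$
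has degree $d_1d_2-1$, and the value is $n+1$.
\end{itemize}

\subsubsection{Subcanonical case}
By \eqref{eq:chsub} and \eqref{eq:numerics}, the first plane gives
$2=d_1\bigl(p+(p+2)d_1-t\bigr)$. So $d_1=2$ and $t=3p+3$. The second plane gives
\[
(n+1)(d_2^2-1)=(2d_2-1)\bigl(td_2-(p+2)(2d_2-1)\bigr).
\]
By \eqref{eq:numerics2} this reads $p(d_2+1)=p(d_2+1)+2-d_2$. Hence $d_2=2$.

\subsubsection{Codimension two case}
By \eqref{eq:chtwo}, the first plane gives $2\lambda=d_1^2+d_1-2$. The second, together with
\eqref{eq:numerics2}, gives $(d_1d_2-1)(d_1+1)=2\lambda d_2$. Hence $d_1=2d_2-1$, and then $q=2$ and
$n=2d_2$.

Let $\Lambda\simeq\PP^2$ be a general fibre of $E'\to\B'$. Since $\dim(W\setminus W^\circ)\leq
n-3=\dim\B'$, the set $\Lambda\setminus W^\circ$ is finite. By Lemma \ref{lem:conormal}, with source and
target exchanged, $\Lambda\cap\sigma^{-1}(D)$ is finite and
$(\sigma^*\Sy|_\Lambda)^{\vee\vee}\simeq\Omega_\Lambda(1)\oplus\O(-1)^{n-2}$. The second Chern number of
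this bundle is $\binom{n-1}2+1=d_1^2-\lambda=c_2(\Sy)$. By Lemma \ref{lem:c2}, the plane
$\sigma(\Lambda)$ misses $D$. It meets $\B$, because $E|_\Lambda$ has degree $d_1$, and it is not
contained in $\B$. The only hypersurface contracted by $\varphi^{-1}$ is $\tau(E)$, with image $\B$.
So $\varphi^{-1}$ is Pfaffian by Proposition \ref{prop:plane}(b).

\subsection{Proof of Theorem \ref{thm:main} when $q=1$}
Now $n=pd_1$ and $d_2=n+1-p$. Put
\[
\delta=H^2H'^{\,n-2}=c_2(\Sy')<d_2^2,\qquad \delta'=H^3H'^{\,n-3},\qquad \G=\N^\vee(H)|_{W^\circ}.
\]
Then $c_1(\G)=-d_2H'$. From $2\ch_2(\N)=(n+1)(H^2+H'^2)-2\ch_2(T_W)$ we obtain
\begin{equation}\label{eq:c2G}
2c_2(\G)=2\ch_2(T_W)-H^2+2d_2HH'+(d_2^2-n-1)H'^2 .
\end{equation}
Define $Z=\delta H'^2-c_2(\G)\in\CH_{n-2}(W)_\QQ$.

\begin{lem}\label{lem:Z}
\begin{enumerate}[(a)]
\item $Z\cdot H'^{\,n-2}=Z\cdot HH'^{\,n-3}=0$.
\item $Z\cdot H^{n-2}\geq0$.
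\item If $Z=0$ and $p\leq2$, then for a general fibre $\Lambda$ of $E\to\B$, the linear space
$\tau(\Lambda)$ misses $D'$, and
$\Sy'(1)|_{\tau(\Lambda)}\simeq\Omega_{\PP^p}(2)\oplus\O^{n-p}$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that $\dim D'\leq n-4$, by an argument of \citet{CN}. Suppose that the fibre of $\tau$
over $y\in\B'$ is a curve. Then $\I_{\B',y}$ has a reduction $J$ with two generators. The ideal $J$ has
height $2$, so it is unmixed. It agrees with $\I_{\B'}$ at the generic point of $\B'$, where it is a
reduction of the maximal ideal. Hence $\I_{\B',y}=J$ and $y\notin D'$. So the fibres over $D'$ have
dimension at least $2$. Since $\tau^{-1}(D')$ is a proper closed subset of $E'$, the claim follows.

On $W^\circ\setminus\tau^{-1}(D')$, the map $\tau^*\Sy'\to\G$ is a map of vector bundles of rank $n$. By
Lemma \ref{lem:conormal}(a) it is an isomorphism outside codimension $2$, hence everywhere. So $Z$ is
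represented by a cycle supported on $\tau^{-1}(D')$. Thus $Z\cdot H'^{\,n-3}=0$, which gives (a).

Let $T\subset W^\circ$ be a smooth irreducible projective surface meeting $\tau^{-1}(D')$ in a finite set.
Then $\G|_T=(\tau^*\Sy'|_T)^{\vee\vee}$. By Lemma \ref{lem:c2}, $Z\cdot T\geq0$, and equality forces
$T\cap\tau^{-1}(D')=\emptyset$. Taking for $T$ the preimage of a general plane of the source gives (b).

Suppose $Z=0$. Taking for $T$ a general complete intersection of very ample divisors shows that
$\dim\tau^{-1}(D')\leq n-3$. If $p=1$, a general $\Lambda$ then misses $\tau^{-1}(D')$. If $p=2$, it meets
this set in finitely many points, and so misses it, as we see by taking $T=\Lambda$.
Lemma \ref{lem:conormal}(b) completes the proof of (c).
\end{proof}

Note that a general $\tau(\Lambda)$ is not contained in $\B'$, because $E\neq E'$. It does meet $\B'$,
because $E'|_\Lambda$ has degree $d_2$.

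\subsubsection{Codimension two case}
Here $d_1=d_2=n$. By \eqref{eq:chtwo} and \eqref{eq:c2G},
\[
Z=\alpha H^2+\beta H'^2,\qquad \alpha=\lambda-\tbinom{n+1}2,\quad\beta=\delta-\tbinom n2 .
\]
Lemma \ref{lem:Z}(a) gives $\alpha\delta+\beta=\alpha\delta'+\beta n=0$. By the Hodge inequality,
$n\delta'\leq\delta^2<n^2\delta$. So $\alpha=\beta=0$.

By Lemma \ref{lem:Z}(c), $\F=\Sy'(1)$ is locally free along the line $\tau(\Lambda)$ and trivial on it.
A general plane $\Pi$ through this line misses $D'$. We have $c_1(\F)=0$ and $c_2(\F)=\beta=0$, so
$\chi(\F(-1)|_\Pi)=0$. Triviality on a line gives $H^0(\F(-1)|_\Pi)=H^2(\F(-1)|_\Pi)=0$, and so $H^1$
vanishes too. A trivialization on the line therefore extends to a map $\O_\Pi^n\to\F|_\Pi$. Its
determinant is a nonzero constant. By Proposition \ref{prop:plane}(a), $\varphi$ is determinantal.

We check that $\B$ is not subcanonical in this case. Otherwise \eqref{eq:key} becomes
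\[
H'^2-AHH'+CH^2=0,\qquad A=2n-t/2,\quad C=n^2-nt/2+\lambda .
\]
We have $H^{n-2}H'^2=n^2-\lambda=\delta$. Multiplying the relation by $H^{n-2}$ and by $H'^{\,n-2}$ gives
$\delta+C=An=1+C\delta$. As $\delta>1$, we get $C=1$, that is, $nt=3n^2+n-2$. So $n$ divides $2$, which is
false.

\subsubsection{Subcanonical case}
By the last paragraph, $p\geq2$. Consider the integers
\[
\theta=t-p-(p+2)d_1,\qquad m=(d_1-1)(p-2)\geq0,\qquad a=\tbinom{d_2}2+1 .
\]
Substituting \eqref{eq:chsub} and $E=d_1H-H'$ in \eqref{eq:c2G}, we find
\[
2Z=d_1\theta\,H^2-(\theta+m)\,HH'+2(\delta-a)\,H'^2 .
\]
A general plane of the source misses $\B$. So Lemma \ref{lem:Z}(b) reads $2(\delta-a)d_1\geq m$, and in
particular $\delta\geq a$. The first equation of Lemma \ref{lem:Z}(a) reads
\begin{equation}\label{eq:theta}
(d_1\theta+2)(\delta-a)+\theta\,(d_1a-d_2)=md_2 .
\end{equation}
We have $d_1a-d_2\geq2a-d_2>d_2(d_2-2)$ and $m=d_2+1-2d_1\leq d_2-3$. If $\theta\geq1$, the left side of
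\eqref{eq:theta} is therefore larger than the right side. If $\theta\leq-1$, the left side is negative.
Hence $\theta=0$.

The two equations of Lemma \ref{lem:Z}(a) now give $2(\delta-a)=md_2$ and $2(\delta-a)d_2=m\delta$. Since
$\delta<d_2^2$, we get $m=0$ and $\delta=a$. Thus $p=2$, $n=2d_1$, $d_2=n-1$ and $Z=0$. By
Lemma \ref{lem:Z}(c), Proposition \ref{prop:plane}(b) applies to the plane $\tau(\Lambda)$, and $\varphi$ is
Pfaffian. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Five quadro-quadric Cremona transformations}\label{sec:quadro}
For a skew $6\times6$ matrix $s$, let $s^\vee$ be the skew matrix of its $4\times4$ Pfaffians, with signs
chosen so that $s^\vee s=\Pf(s)I$. For $m\geq0$ define
\[
\varphi_m:\PP^{14+6m}\dashrightarrow\PP^{14+6m},\qquad [s,v]\longmapsto[s^\vee,sv],
\]
where $v$ is a $6\times m$ matrix. The composition of $\varphi_m$ with $(s,v)\mapsto(-s^\vee,sv)$ is
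multiplication by $\Pf(s)$. So $\varphi_m$ is a Cremona transformation of type $(2,2)$.

\begin{thm}\label{thm:five}
Let $\varphi$ be an almost special Cremona transformation such that $\O(1)$ generates $\Pic\B^\circ$.
Then $\varphi$ is one of the following:
\begin{enumerate}[(a)]
\item a Pfaffian transformation;
\item one of $\varphi_0,\varphi_1,\varphi_2,\varphi_3$;
\item the transformation of $\PP^{26}$ given by the quadrics through the Severi variety $E_6$.
\end{enumerate}
Conversely, the five transformations in (b) and (c) satisfy these hypotheses. So does a general Pfaffian
transformation of $\PP^n$, for every even $n\geq8$.
\end{thm}

\subsection{The examples}\label{sub:examples}
\begin{rem}\label{rem:lefschetz}
Let $\varphi$ be almost special and $c=\codim\B$. The hypothesis on $\Pic\B^\circ$ holds whenever
$\dim\B\geq c+2$ and $\Sing\B$ is empty or has codimension at least $c+3$ in $\B$. Indeed, a general linear
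section of $\B$ of dimension $c+2$ is then smooth, and $\O(1)$ generates its Picard group by the
Barth--Larsen theorem. The group $\Pic\B^\circ$ is the class group of the normalization of
$\B_{\mathrm{red}}$. For a normal projective variety of dimension at least $4$, the class group does not
change on passing to a general member of an ample base point free system \citep{RaS}.
\end{rem}

\subsubsection{The two series}
Let $L(x)$ be a general skew matrix of linear forms of odd size $n+1\geq5$. The locus $\{L(x)y=0\}$ is the
zero scheme of a general section of $\O(1)\boxtimes\Omega(2)$, so it is smooth of dimension $n$. Both its
projections are surjective with linear fibres. It is therefore the graph of a Pfaffian Cremona
transformation. The matrix has corank $2i+1$ in codimension $i(2i+1)$, and the fibres there are
$\PP^{2i}$. The connected scheme $\B$ is singular only where $i\geq2$. So $\Sing\B$ has codimension at
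least $7$ in $\B$, and its preimage has codimension at least $6$. The transformation is almost special,
and Remark \ref{rem:lefschetz} applies for $n\geq8$.

The base scheme of its inverse is the degeneracy locus of a general map $\O^{n+1}\to\Omega(2)$. That of a
general determinantal transformation, $n\geq3$, is the degeneracy locus of a general map
$\O^{n+1}\to\O(1)^n$. In both cases the fibres $\PP^i$ occur in codimension $i(i+1)$, and the singular
points have $i\geq2$. So both cases of Theorem \ref{thm:main}(a) occur in all admissible dimensions.

\subsubsection{The transformations $\varphi_m$}
\begin{lem}\label{lem:phim}
The transformation $\varphi_m$ satisfies the hypotheses of Theorem \ref{thm:five} if and only if $m\leq3$.
It is special only for $m=0$.
\end{lem}
\begin{proof}
The base scheme contains the linear space $P=\{s=0\}$, of dimension $6m-1$. The scheme $\B\setminus P$ is a
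vector bundle of rank $4m$ over $\GG(1,5)$. It is smooth of dimension $8+4m$, with Picard group
$\ZZ\,\O(1)$. If $m\geq5$, then $\B$ is reducible. If $m\leq4$, every $v$ is annihilated by some $s$ of rank
$2$, so $\B$ is irreducible.

Let $m=4$ and suppose that the hypotheses hold. Then $\Sing\B$ has codimension at least $2$ in $\B$, and $P$
is a divisor. Its class is trivial on $\B\setminus P$ and is a multiple of $\O(1)$, so it is trivial on
$\B^\circ$. This is absurd, since $P$ meets a general curve section of $\B$.

Let $m\leq3$. Then $P$ has codimension at least $3$ in $\B$, so $\O(1)$ generates $\Pic\B^\circ$. Near a
point of $P$ where $v$ has rank $\rho$, regular changes of bases in $\CC^6$ and $\CC^m$ put $v$ in the block
diagonal form $\operatorname{diag}(I_\rho,v')$. Let $s'$ be the lower right block of $s$, of size $6-\rho$.
The ideal of $\B$ is locally generated by the entries of the first $\rho$ columns of $s$, the $4\times4$
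Pfaffians of $s'$, and the entries of $s'v'$. For $\rho=3$ this shows that $\B$ is smooth there.
For $\rho=1$ we have $5m+5$ generators along a locus of dimension $m+4$. For $\rho=2$ we have $4m+2$
generators along a locus of dimension $2m+7$. In both cases the preimage in $\Gamma$ has dimension at most
$6m+8=n-6$. So $\varphi_m$ is almost special.

Finally, if $m\geq1$ and $\rho=1$, only five of the generators have a linear term, while
$\codim\B=6+2m$. So $\B$ is singular.
\end{proof}

\subsection{The associated algebras}
By a \emph{possibly degenerate composition algebra} we mean a finite-dimensional unital alternative
$\CC$-algebra $A$ with an involution $a\mapsto\bar a$ whose fixed elements are the scalars. Its norm is
$N(a)=a\bar a$. Such algebras are classical. The planes over some of them are studied by \citet{LM} and
\citet{DS}.

\begin{prop}\label{prop:jordan}
Let $\varphi$ have type $(2,2)$, and suppose that $g(f(x))=e(x)\,x$ with $e$ irreducible. Then $\varphi$ is
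the adjoint map $x\mapsto x^\#$ of $\Herm_3(A)$, for a possibly degenerate composition algebra $A$. One has
$A=A_0\oplus I$, where $A_0$ is a nondegenerate composition subalgebra and the ideal $I$ is the radical of
the norm.
\end{prop}
\begin{proof}
By \citet{PR}, every Cremona transformation of type $(2,2)$ is the adjoint map of a Jordan algebra $J$ of
rank three, whose generic norm is $e$. We use the structure theory of \citet{jacobson}. Let $R$ be the
radical of $J$. The generic minimal polynomial of $J$ is a product of powers of those of the simple
factors of $J/R$. Since $e$ is an irreducible cubic, $J/R$ is simple of rank three. It lifts to a
subalgebra $\Herm_3(A_0)\subset J$, with $A_0$ a nondegenerate composition algebra.

Let $e_1,e_2,e_3$ be the diagonal idempotents. By the coordinatization theorem, $J=\Herm_3(A)$ and
$R=\Herm_3(I)$, where $A=A_0\oplus I$ is alternative with involution. The fixed elements of $A$ correspond
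to the Peirce space $J_{11}$. For $z\in R\cap J_{11}$, the element $e_1+z+2e_2+3e_3$ is annihilated by
$(X-1)(X-2)(X-3)$. Hence $z(z-e_1)(z-2e_1)=0$, and $z=0$ because $z$ is nilpotent. So the fixed elements are
the scalars. In particular, $l+\bar l\in I\cap\CC=0$ for $l\in I$. Since $I$ is an ideal, it is orthogonal
to $A$.
\end{proof}

\begin{lem}\label{lem:radical}
If $\dim A_0=8$, then $I=0$. If $\dim A_0=4$, then $\dim I$ is even and determines $A$.
\end{lem}
\begin{proof}
This is the usual Cayley--Dickson computation. Let $a,b\in A_0$ and $l,l'\in I$. The involution is $-1$ on
$I$, so $la=\bar al$. Linearizing $\bar x(xz)=N(x)z$ gives
\[
a(lz)=l(\bar az)\qquad\text{for all }z\in A .
\]
With $z=\bar b$ this yields $a(bl)=(ba)l$. So left multiplication is a unital anti-homomorphism
$A_0\to\operatorname{End}(I)$. The octonions are simple and not associative, which proves the first claim.

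If $A_0=M_2(\CC)$, then $I$ is a sum of copies of the two-dimensional simple module, and it remains to see
that $I^2=0$. The identities above give
\[
(ba)(ll')=a\bigl(b(ll')\bigr)=l\bigl(\bar a(\bar bl')\bigr)=l\bigl((\overline{ab})\,l'\bigr)=(ab)(ll').
\]
We can choose $ab-ba$ invertible. Hence $ll'=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:five}}
The base locus is subcanonical. By Theorem \ref{thm:main} we may assume that $\varphi$ has type $(2,2)$. By
Lemma \ref{lem:ESB}, Proposition \ref{prop:jordan} applies. Formula \eqref{eq:numerics} gives
$\dim\B=2\dim A$.

On the chart $x_{11}=1$, the equations $x^\#=0$ include
\[
x_{22}=N(x_{12}),\qquad x_{33}=N(x_{13}),\qquad x_{23}=\bar x_{12}x_{13}.
\]
These define an affine space of dimension $2\dim A$, which must coincide with $\B$ on this chart. So $\B$ is
smooth wherever some diagonal entry is nonzero.

Let $\B_0\subset\B$ be the Severi variety of $\Herm_3(A_0)$. The projection $A\to A_0$ induces a retraction
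of an open subset of $\B$ onto $\B_0$. Suppose $\dim A_0\leq2$. Then $\B_0$ is the Veronese surface or
$\PP^2\times\PP^2$. The locus in $\B_0$ where all diagonal entries vanish is empty or a curve, respectively.
Hence $\Pic(\B_0\cap\B^\circ)=\Pic\B_0$, and the retraction shows that $\Pic\B^\circ$ surjects onto this
group. This is impossible, because $\O(1)$ does not generate $\Pic\B_0$.

If $\dim A_0=8$, we are in case (c) by Lemma \ref{lem:radical}. If $\dim A_0=4$, the same lemma shows that
$n=14+6m$ for some $m$, and that $m$ determines $\varphi$. Proposition \ref{prop:jordan} also applies to
$\varphi_m$, with $e=\Pf(s)$. This cubic depends on exactly $15=3+3\cdot4$ variables, so the algebra of
$\varphi_m$ also has $\dim A_0=4$. Hence $\varphi=\varphi_m$, and $m\leq3$ by Lemma \ref{lem:phim}.

The converse was shown in Subsection \ref{sub:examples}, except for (c), where it is classical. \qed

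\subsection{Applications}
\subsubsection{Local complete intersections and special transformations}
\begin{cor}
Let $\varphi$ be a Cremona transformation of $\PP^n$ whose base scheme is a normal irreducible local
complete intersection.
\begin{enumerate}[(a)]
\item If $n\geq10$, then $\varphi$ is quadratic.
\item If $\B$ is smooth and $2\dim\B\geq n+2$, then $\B$ is a Pfaffian fivefold in $\PP^8$, or
$\GG(1,5)\subset\PP^{14}$, or $E_6\subset\PP^{26}$.
\end{enumerate}
\end{cor}
\begin{proof}
The exceptional divisor of $\sigma$ is a projective bundle over $\B$, so $\varphi$ is almost special. Suppose
$2\dim\B\geq n+2$. Then $H^i(\PP^n,\ZZ)\to H^i(\B,\ZZ)$ is bijective for $i\leq2$
\citep[\S9]{FL}. Since $\B$ is normal, $\Pic^0\B$ is an abelian variety, and it is trivial because
$H^1(\B,\ZZ)=0$. So $\O(1)$ generates $\Pic\B$. As $\omega_\B$ is invertible, $\B$ is subcanonical.

If moreover $\varphi$ is Pfaffian and $n\geq10$, its matrix has corank at least $5$ at some point. There the
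ideal of $\B$ has height $3$ and needs at least five generators \citep{BE}, a contradiction. Now (b) follows
from Theorem \ref{thm:five} and Lemma \ref{lem:phim}.

For (a), let $d_1\geq3$. By \eqref{eq:numerics}, $2\dim\B-n=n-2p-2=p(d_1-2)+q-3$. If this number is at most
$1$, then $p\leq3$ and $n\leq9$. Otherwise $\varphi$ is Pfaffian by Theorem \ref{thm:main}, and again
$n\leq9$.
\end{proof}

\subsubsection{Summary table}
Table \ref{table} lists the transformations of Theorem \ref{thm:five}. The algebra of $\varphi_1$ has
dimension $6$ and contains $M_2(\CC)$, so it is the algebra of sextonions.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{cccll}
\hline
$n$ & Type & $\dim\B$ & Transformation & Special\\
\hline\hline
$2d$ & $(d,2d-1)$ & $2d-3$ & Pfaffian & only if $d\leq4$\\
$14$ & $(2,2)$ & $8$ & $\varphi_0$, with $\B=\GG(1,5)$ & yes\\
$20$ & $(2,2)$ & $12$ & $\varphi_1$, with $\B$ the sextonionic plane & no\\
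$26$ & $(2,2)$ & $16$ & $\B=E_6$ & yes\\
$26$ & $(2,2)$ & $16$ & $\varphi_2$ & no\\
$32$ & $(2,2)$ & $20$ & $\varphi_3$ & no\\
\hline
\end{tabular}
\caption{Almost special Cremona transformations for which $\O(1)$ generates $\Pic\B^\circ$.}
\label{table}
\end{table}

\subsection{Remarks on the hypotheses and further problems}\label{sub:open}
Some condition on the graph is needed. The inversion of skew $2k\times2k$ matrices, $k\geq4$, has type
$(k-1,k-1)$, and its base locus is normal and arithmetically Gorenstein of codimension $6$.
The subcanonical hypothesis cannot be dropped either, as the special transformations of types $(2,4)$ and
$(2,5)$ show \citep{CK89,sta-examples}.

Two questions are not addressed here. The first is to classify the almost special transformations with
$\codim\B\geq3$ and $\B$ not subcanonical; the special ones among them satisfy $2\dim\B\leq n+1$. The second
is to decide which algebras with $\dim A_0\leq2$ in Proposition \ref{prop:jordan} give almost special
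transformations.

\end{document}
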